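\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\cM}{\mathcal M}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cU}{\mathcal U}
\newcommand{\e}{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{theoalph}{Theorem}
\renewcommand{\thetheoalph}{\Alph{theoalph}}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\numberwithin{equation}{section}

\title{Stably ergodic geodesic flows with conjugate points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a criterion for the Kolmogorov property of partially hyperbolic contact flows that assumes neither center bunching nor accessibility. We use it to show that every closed complex hyperbolic manifold of real dimension four carries a $C^2$-open set of Riemannian metrics with conjugate points whose geodesic flows are ergodic, and in fact Kolmogorov, for the Liouville measure. Thus a $C^2$-stably ergodic geodesic flow need not be Anosov.
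\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main results}
Let $(M,g)$ be a closed Riemannian manifold. Its geodesic flow $\varphi^t$ moves a unit vector along the geodesic it determines, and preserves the Liouville measure on $T^1M$. In negative curvature this flow is Anosov, hence ergodic \cite{An}. The Anosov property survives $C^2$-small changes of the metric, so these flows are \emph{stably ergodic}. It also restricts the geometry. Anosov metrics have no conjugate points \cite{Kl}, and they form the $C^2$-interior of the set of metrics without conjugate points \cite{Ru}.

For an individual metric, conjugate points are compatible with ergodicity. There are examples on the two-sphere \cite{Do} and on every closed three-manifold \cite{KB}, and Burns, Gedeon and Ruan \cite{BGR} recently constructed Bernoulli examples on all products of spheres. These constructions leave open the following problem.

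\begin{question}\label{q}
Can the geodesic flow of a metric with conjugate points be stably ergodic?
\end{question}

On surfaces, in the $C^2$ topology, it cannot: Knieper and Schulz \cite{KS}, using work of Contreras and Mazzucchelli \cite{CM}, showed that stable ergodicity, and even robust transitivity, forces the Anosov property. In higher dimensions, Carneiro and Pujals \cite{CP} deformed locally symmetric metrics into metrics whose geodesic flow is partially hyperbolic but not Anosov. De Jesus, Pi\~neyr\'ua and Roma\~na found ergodic examples of this kind without conjugate points \cite{JPR1}. They then proved that there is a $C^2$-open set of metrics with conjugate points and topologically transitive geodesic flow \cite[Theorem A]{JPR2}, and raised Question \ref{q} in the last section of that paper. We answer it.

\begin{theoalph}\label{A}
Let $M$ be a closed complex hyperbolic manifold of real dimension four. In the space of $C^3$ Riemannian metrics on $M$ there is a nonempty $C^2$-open set $\cU$ such that every $g\in\cU$ has conjugate points, and the geodesic flow of every $g\in\cU$ has the Kolmogorov property for the Liouville measure. In particular, it is ergodic and mixing.
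\end{theoalph}

The set $\cU$ contains $C^\infty$ metrics. Since the Liouville measure has full support, these flows are topologically mixing, so Theorem \ref{A} strengthens \cite[Theorem A]{JPR2} in the same topology. As far as we know, no stably ergodic geodesic flow outside the Anosov class was known before.

The usual route to stable ergodicity is the theorem of Burns and Wilkinson \cite{BW}, which requires accessibility and center bunching. The symmetric flow has exponents $\pm1$ and $\pm2$, exactly the ratio at which center bunching fails, and none of the flows in Theorem \ref{A} is center bunched. Known density and genericity results, such as those of Fisher and Hasselblatt \cite{FH} for contact flows and of Avila, Bochi and Wilkinson \cite{ABW} for symplectic maps, use perturbations that are not Riemannian.

We use a new criterion instead. Its three hypotheses are defined in Sections \ref{s:pre} and \ref{s:rough}. Informally, a partially hyperbolic contact flow is \emph{pinched} if its strong rates are close to $\pm2$ and its center rates are at most slightly larger than $1$ in absolute value. It has a \emph{small hole} if it agrees with an Anosov flow outside a region that every strong leaf can avoid. It is \emph{rough} if each strong bundle fails to be Lipschitz along the other strong foliation, in a full set of center directions.

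\begin{theoalph}\label{B}
A pinched contact flow that has a small hole and is rough has the Kolmogorov property for the contact volume.
\end{theoalph}

In dimension four we show that roughness holds throughout a $C^2$-open set of metrics. In higher dimensions we obtain it by perturbation, which answers Question \ref{q} in the $C^3$ topology in every even dimension larger than two.

\begin{theoalph}\label{C}
Every closed complex hyperbolic manifold of real dimension at least four carries a nonempty $C^2$-open set of $C^3$ metrics with conjugate points, in which the metrics with Kolmogorov geodesic flow contain a $C^3$-open and $C^2$-dense subset.
\end{theoalph}

\subsection{Strategy of the proofs}
Let $u$ be a bounded function that is essentially constant along both strong foliations, and let $u_r$ be its average over balls of radius $r$.

\begin{itemize}
\item[\textbf{Step 1}:] The strong bundles are almost $\frac12$-H\"older, so $u_r$ is nearly constant on strong arcs somewhat shorter than $r^{1/2}$. Where the bundles are no better than $\frac12$-H\"older, quadrilaterals made of such arcs fail to close by much more than $r$. There $u_r$ is nearly constant on a ball of radius $r^{0.97}$.
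\item[\textbf{Step 2}:] Starting from a Lebesgue point of $u$, we slide along strong unstable leaves to reach an orbit that avoids the hole and along which Step 1 applies. This carries the value of $u$ to one fixed periodic orbit, and leads to Theorem \ref{B}.
\item[\textbf{Step 3}:] We deform the symmetric metric near two geodesic arcs. The first deformation creates conjugate points. The second slightly raises the weak exponents of a closed geodesic.
\item[\textbf{Step 4}:] If roughness failed, the center bundle would be as regular at this closed geodesic as it is along orbits that keep away from it. The change of exponents would then make a plane field integrable, although it is close to a contact structure.
\end{itemize}

Several ideas are borrowed. The deformation is a variant of those in \cite{CP,JPR1}. The keep-away argument goes back to Ma\~n\'e \cite{Ma}, and it underlies the SH properties of \cite{PS,JPR2}. The first estimate in Step 1 is a form of the commutator estimate of DiPerna and Lions \cite{DL}. Roughness is used as a nondegeneracy condition by Hairer and Pillai \cite{HP}, and is related to the quantitative non-integrability of \cite{EPZ}. Playing periodic data against integrability is in the spirit of Gan and Shi \cite{GS}. Lemma \ref{l:two} uses a standard argument for nearly conformal cocycles, as in \cite{KaS}, and the passage from ergodicity to the Kolmogorov property uses the contact quadrilaterals of \cite{KB}.

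\subsection{Organization of the paper}
Section \ref{s:pre} collects background. Section \ref{s:rough} introduces roughness and carries out Step 1. Theorems \ref{B}, \ref{A} and \ref{C} are proved in Sections \ref{s:crit}, \ref{s:A} and \ref{s:more}, respectively.

\section{Preliminaries}\label{s:pre}

\subsection{Pinched contact flows}
Let $\cM$ be a closed manifold with a smooth Riemannian metric. A \emph{contact flow} is the Reeb flow $\varphi^t$ of a $C^3$ contact form $\alpha$. We write $X$ for its generator, $\omega=d\alpha$, and $m$ for the normalized contact volume. We fix
\[
\eta=10^{-6},\qquad \theta=0.499 .
\]
Positive constants $C,c$ may depend on the flows under discussion and may change from line to line.

\begin{df}
A contact flow is \emph{pinched} if there is a continuous invariant splitting $\ker\alpha=E^{ss}\oplus E^c\oplus E^{uu}$, with $E^{ss}$ and $E^{uu}$ orientable line bundles, such that for $t\ge0$
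\[
ce^{(2-\eta)t}\le\|D\varphi^t|E^{uu}\|,\ \|D\varphi^{-t}|E^{ss}\|\le Ce^{(2+\eta)t},
\qquad \|D\varphi^{\pm t}|E^c\|\le Ce^{(1+\eta)t}.
\]
It is \emph{pinched Anosov} if moreover $E^c=E^{ws}\oplus E^{wu}$ invariantly, with $\|D\varphi^t|E^{ws}\|$ and $\|D\varphi^{-t}|E^{wu}\|$ at most $Ce^{-(1-\eta)t}$.
\end{df}

By the cone criterion, both conditions persist under $C^1$-small changes of the flow. Invariance of $\omega$ shows that $E^c$ is $\omega$-orthogonal to $E^{ss}\oplus E^{uu}$. Put $E^{cs}=E^{ss}\oplus E^c\oplus\R X$ and, in the Anosov case, $E^u=E^{wu}\oplus E^{uu}$ and $E^s=E^{ws}\oplus E^{ss}$. We use the following classical facts \cite{HPS,BP,Pe}.

\begin{itemize}
\item[(F1)] All these bundles are H\"older. The strong bundles are $\theta$-H\"older, because $\theta(2+\eta)<1-2\eta$. The bundles $E^{uu},E^{ss},E^u,E^s$ are tangent to foliations $W^{uu},W^{ss},W^u,W^s$ with uniformly $C^2$ leaves.
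\item[(F2)] The conditional measures of $m$ on plaques of these foliations have densities whose logarithms are uniformly H\"older. The same holds for the conditional measures on $W^{uu}$ of the Riemannian volume of a leaf of $W^u$.
\item[(F3)] For any fixed time map of the flow there is a locally invariant continuous family of $C^1$ discs, the \emph{center-stable plaques}, such that the plaque of $x$ is tangent at $x$ to $E^{cs}(x)$ \cite[Theorem 5.5]{HPS}. A point $y$ of this plaque satisfies $d(\varphi^tx,\varphi^ty)\le Ce^{(1+2\eta)t}d(x,y)$ for $t\ge0$, as long as the right side is small.
\item[(F4)] Every set in the Pinsker algebra of $\varphi^1$ agrees modulo null sets with a union of $W^{uu}$-leaves, and also with a union of $W^{ss}$-leaves \cite[Proposition 5.1]{BP}.
\end{itemize}
The Pinsker algebra contains the invariant sets, and the Kolmogorov property means that it is trivial.

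Let $e^u,e^s$ be continuous unit vector fields spanning the strong bundles. Let $h^u_a,h^s_a$ move points by signed length $a$ along the strong leaves. In charts,
\begin{equation}\label{e:taylor}
h^u_ay=y+a\,e^u(y)+O(a^2),
\end{equation}
and likewise for $h^s$. Hence, if $d(x,y)\le\rho$,
\begin{equation}\label{e:slide}
d(h^u_ax,h^u_ay)=d(x,y)+O(|a|\rho^\theta+a^2+\rho^2).
\end{equation}
Since $h^u_a$ preserves each strong unstable leaf and its arclength, (F2) shows that its Jacobian is $1+O(|a|^c)$. This holds for $m$ and, in the Anosov case, for the volume of each unstable leaf.

\subsection{Averages of saturated functions}
Let $\cF$ be the set of measurable functions $u:\cM\to[-1,1]$ such that $\|u\circ\varphi^t-u\|_\infty\le|t|$ for all $t$ and, for each of the two strong foliations, $u$ agrees almost everywhere with a function constant on its leaves. If $u\in\cF$, then $u^t:=u\circ\varphi^{-t}\in\cF$. Write $u_r(x)$ for the $m$-average of $u$ over $B(x,r)$, and $u^t_r=(u^t)_r$.

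We always put $n=\log(1/r)$. Points and functions may depend on $r$, and $o(1)$ denotes a quantity that tends to zero with $r$. The estimates in the next lemma and in Section \ref{s:rough} are uniform over $u\in\cF$ and over the points involved.

\begin{lem}\label{l:av}
Let $u\in\cF$.
\begin{enumerate}
\item $|u_r(x)-u_r(y)|\le Cd(x,y)/r$.
\item If $|a|\le r^{0.52}$, then $u_r(h^u_ax)$, $u_r(h^s_ax)$ and $u_r(\varphi^ax)$ all equal $u_r(x)+o(1)$.
\item If $u\ge0$, $t\ge0$ and $r'e^{(2+\eta)t}=o(r)$, then the average of $y\mapsto u^t_{r'}(\varphi^ty)$ over $B(x,3r/4)$ is at most $Cu_r(x)$.
\end{enumerate}
\end{lem}

\begin{proof}
Item (1) is clear. By \eqref{e:slide} for $a$ and $-a$, the set $h^u_aB(x,r)$ lies between the balls of radii $r\pm o(r)$ about $h^u_ax$. The Jacobian is $1+o(1)$, and $u\circ h^u_a=u$ almost everywhere. This proves (2) for $h^u$, and the other cases are similar. In (3), the set $\varphi^{-t}B(\varphi^ty,r')$ lies in $B(x,r)$, so the claim follows from Fubini's theorem.
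\end{proof}

\section{The roughness property}\label{s:rough}

\subsection{Flows with a small hole}
We compare a pinched flow $\varphi$ with a pinched Anosov flow $\psi$ on the same manifold. Objects attached to $\psi$ carry a hat, and $B^u(x,\rho)$ denotes a ball in the leaf $\hat W^u(x)$.

\begin{df}\label{d:hole}
A pinched flow $\varphi$ \emph{has a small hole} if there are a pinched Anosov flow $\psi$, open sets $\Omega\subset\overline\Omega\subset\Omega^+$, a closed set $S$, numbers $T,\delta>0$ and a point $p=\psi^Tp$ as follows. The two contact forms agree on $\Omega^+$, the orbit of $p$ lies in $S$, and the conditions below hold for $(\varphi,\psi)$ and for the time-reversed flows.
\begin{itemize}
\item[(H1)] If $d(x,S)\le10\delta$ and $|t|\le T$, then $\psi^tx\in\Omega$. Also $\|D\varphi^{-T}|E^{uu}\|\le\frac12$ and $\|D\psi^{-T}|\hat E^u\|\le\frac12$.
\item[(H2)] For every $x$ there are $a,b\in[-\delta,\delta]$ such that $\varphi^{kT}h^u_ax\in S$ and $\psi^{kT}\hat h^u_bx\in S$ for all $k\ge1$.
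\item[(H3)] Every ball $B^u(x,\delta)$ contains a point whose forward orbit lies in $\Omega$ and converges to the orbit of $p$.
\end{itemize}
\end{df}

We call the multiples of $T$ \emph{marked times}, and write $[t]$ for the largest marked time not exceeding $t$. By (H1), an orbit stays in $\Omega$ as long as it is within $10\delta$ of $S$ at marked times. The two flows agree on $\Omega^+$. Therefore $E^{cs}(x)=\hat E^{cs}(x)$ if the forward orbit of $x$ lies in $\Omega^+$, and $E^{uu}(x)=\hat E^{uu}(x)$ if the backward orbit does.

Let $\cH$ be the set of points whose orbit lies in $\Omega$ and converges to the orbit of $p$ in both time directions. The shadowing lemma for $\psi$ lets us \emph{concatenate} orbits in $\Omega$ at ends that are asymptotic to the orbit of $p$. The result is an orbit in $\Omega$ that follows the given ones as closely as we wish. If the first piece is the forward orbit of $w$, the new orbit can start in $\hat W^u(w)$, arbitrarily close to $w$.

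\subsection{Roughness and its propagation}
Embed $\cM$ in a Euclidean space, and extend $\omega_x$ to all ambient vectors by orthogonal projection. For a unit vector $v\in E^c(x)$ put
\[
R^u(v,a)=|\omega_x(v,e^s(h^u_ax))|,\qquad R^s(v,a)=|\omega_x(v,e^u(h^s_ax))|.
\]
Both functions are continuous and vanish at $a=0$.

\begin{df}\label{d:rough}
A pinched flow with a small hole is \emph{rough} if for every $K$ there are $y^u,y^s\in\cH$ with the following property. For $*\in\{u,s\}$ and every unit vector $v\in E^c(y^*)\cap\hat E^*(y^*)$, we have $R^*(v,a)>K|a|$ for some $|a|\le1$.
\end{df}

Once $K$ exceeds a threshold, this inequality propagates to all smaller scales.

\begin{lem}\label{l:prop}
For every pinched flow with a small hole there is $K_0$ such that the following holds. Suppose that $\varphi^{[0,t]}x\subset\Omega^+$, and that the unit vector $v\in E^c(x)$ has components $|v^u|\ge|v^s|$ in $\hat E^u\oplus\hat E^s$. Let $w=D\varphi^tv/|D\varphi^tv|$, let $|b|\le1$, and define $a$ by $\varphi^th^u_ax=h^u_b\varphi^tx$. Then $|a|\le Ce^{-(2-\eta)t}$ and
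\[
R^u(v,a)\ge ce^{-(1+2\eta)t}\bigl(R^u(w,b)-K_0|b|\bigr).
\]
The same holds for the reversed flow.
\end{lem}

\begin{proof}
Put $x'=h^u_ax$, $v_\tau=D\varphi^\tau v$, $e_\tau=D\varphi^\tau e^s(x')$ and $I(\tau)=\omega_{\varphi^\tau x}(v_\tau,e_\tau)$. The flow is $C^2$ and preserves $\omega$. So, within one unit of time from $\tau$, the function $I$ changes by at most $C|v_\tau||e_\tau|\,d(\varphi^\tau x,\varphi^\tau x')$. For $0\le\tau\le t$ we have
\[
|v_\tau|\le Ce^{-(1-\eta)(t-\tau)}|v_t|,\qquad |e_\tau|\le Ce^{(2+\eta)(t-\tau)}|e_t|,
\]
and the leaf distance from $\varphi^\tau x$ to $\varphi^\tau x'$ is at most $Ce^{-(2-\eta)(t-\tau)}|b|$. Summing a geometric series gives $|I(0)-I(t)|\le K_0|b||v_t||e_t|$. Finally, $|I(t)|=|v_t||e_t|R^u(w,b)$ and $|v_t||e_t|\ge ce^{-(1+2\eta)t}$.
\end{proof}

From here to the end of Section \ref{s:crit}, the flow is rough. Fix $y^u,y^s$ for $K=K_0$. By compactness there is $\varrho>0$ such that
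\begin{equation}\label{e:open}
\max_{|b|\le1}\bigl(R^*(w,b)-K_0|b|\bigr)\ge\varrho
\end{equation}
whenever $d(z,y^*)<2\varrho$ and $w\in E^c(z)$ is a unit vector at angle less than $\varrho$ from $\hat E^*(z)$.

\begin{df}
An orbit segment \emph{makes a visit} if it meets both $B(y^u,\varrho)$ and $B(y^s,\varrho)$. A point is \emph{$r$-regular} if its orbit lies in $\Omega^+$ during $[-0.41n,0.41n]$, meets $B(y^u,2\varrho)$ during $[0.4n,0.41n]$, and meets $B(y^s,2\varrho)$ during $[-0.41n,-0.4n]$.
\end{df}

\subsection{Averages near regular points}

\begin{prop}\label{p:flat}
If $x$ is $r$-regular and $u\in\cF$, then $u_r(y)=u_r(x)+o(1)$ for all $y\in B(x,r^{0.97})$.
\end{prop}

\begin{proof}
Work in normal coordinates with origin $x$. Let $\mathcal A$ consist of the vectors
\[
e^s(h^u_ax)-e^s(x),\qquad e^u(h^s_ax)-e^u(x)\qquad(|a|\le r^{0.79}),
\]
together with $r^{0.394}$ times each of $e^u(x),e^s(x),X(x)$. By (F1), all of them have length $O(r^{0.394})$.

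Let $v\in E^c(x)$ be a unit vector. If $|v^u|\ge|v^s|$, its image at a time in $[0.4n,0.41n]$ makes angle $o(1)$ with $\hat E^u$. Lemma \ref{l:prop} and \eqref{e:open} then give $w\in\mathcal A$ with $|\omega(v,w)|\ge r^{0.411}$. If $|v^u|\le|v^s|$, the reversed flow gives the same conclusion. Hence the projection to $E^c(x)$ of the convex hull of $\pm\mathcal A$ contains the ball of radius $cr^{0.411}$. The other components can be cancelled with the last three vectors. So the convex hull itself contains the ball of radius $cr^{0.411}$ in $T_x\cM$.

Since $0.55+0.411<0.97$, Carath\'eodory's theorem shows that each point of $B(x,r^{0.97})$ is a sum of at most $\dim\cM+1$ vectors $sw$, with $w\in\mathcal A$ and $|s|\le r^{0.55}$. It therefore suffices to prove that
\[
u_r(y+sw)=u_r(y)+o(1)\qquad\text{whenever }|y|=O(r^{0.944}).
\]
For the last three vectors this follows from \eqref{e:taylor} and Lemma \ref{l:av}. Let $w=e^s(h^u_ax)-e^s(x)$; the remaining case is symmetric. By \eqref{e:taylor} and (F1), each of the points
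\[
h^u_{-a}h^s_sh^u_ay\qquad\text{and}\qquad h^s_s(y+sw)
\]
equals $y+s\,e^s(h^u_ax)$, up to an error
\[
O\bigl(a^2+s^2+|a|r^{0.55\theta}+|s|r^{0.944\theta}\bigr)=O(r^{1.02}).
\]
Items (1) and (2) of Lemma \ref{l:av} finish the proof.
\end{proof}

\begin{cor}\label{c:slide}
Let $u\in\cF$ and $0\le t\le10n$. If $\varphi^\tau x$ is $r$-regular for all $\tau\in[0,t]$, then $u^t_r(\varphi^tx)=u_r(x)+o(1)$.
\end{cor}

\begin{proof}
It suffices to treat $t\le n/200$. Let $B=B(x,r^{0.985})$. Then $\varphi^tB\subset B(\varphi^tx,r^{0.97})$. The $r$-neighborhood of the boundary of $\varphi^tB$ pulls back into an annulus of width $r^{0.989}$, so it has measure $o(m(B))$. Thus $u^t$ and $u^t_r$ have the same average over $\varphi^tB$, up to $o(1)$. The first average is the average of $u$ over $B$. The second is $u^t_r(\varphi^tx)+o(1)$, by Proposition \ref{p:flat}. Now compare with the case $t=0$.
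\end{proof}

\section{Ergodicity criterion}\label{s:crit}

\subsection{Steering along strong unstable leaves}
This subsection concerns only $\psi$. We show that a definite proportion of every small unstable ball can be steered so as to make a visit while avoiding the hole.

For $s>0$ put $\tau=[0.3s]$. A point $y$ is \emph{$s$-steerable} if there is $y'\in\hat W^{uu}(y)$, called a \emph{witness}, such that:
\begin{itemize}
\item the strong unstable distance from $\psi^\tau y$ to $\psi^\tau y'$ is at most $2\delta$;
\item the orbit of $y'$ lies in $\Omega$ from time $\tau$ on, makes a visit during $[\tau,3s]$, and lies in $S$ at all marked times $\ge3s$.
\end{itemize}

\begin{lem}\label{l:steer}
There is $c>0$ such that, for all large $s$ and all $z$, the $s$-steerable points occupy a proportion at least $c$ of the volume of $B^u(z,e^{-s})$.
\end{lem}

\begin{proof}
Let $\beta(s)$ be the infimum of this proportion over $z$, and put $\rho=e^{-s}$. In this proof $o(1)$ refers to $s\to\infty$.

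Applying (H2) at $\psi^\tau z$, we get $z'=\hat h^u_az$, with $|a|\le\rho^{0.59}$, whose orbit is in $S$ at all marked times after $\tau$. Let $B'=B^u(z',\rho-\rho^{1.05})$. By \eqref{e:slide}, the map $\hat h^u_{-a}$ sends $B'$ into $B^u(z,\rho)$, and its Jacobian is $1+O(\rho^c)$. So we may estimate instead the proportion of $y_1\in B'$ for which $y=\hat h^u_{-a}y_1$ is $s$-steerable. The orbit of $y_1$ is $o(1)$-close to that of $z'$ until time $0.49s$. By bounded distortion, the strong unstable distance from $\psi^\tau y$ to $\psi^\tau y_1$ is at most $\delta+o(1)$.

\emph{Recursion.} Put $t_1=[0.1s]$ and $s'=0.95s$. Suppose that $\psi^{t_1}y_1$ is $s'$-steerable, with witness $\psi^{t_1}y'$. The time $t_1+[0.3s']$ lies in $[0.38s,0.39s]$. At marked times up to it, the strong unstable distance between the orbits of $y'$ and $y_1$ is at most $2\delta$, and at time $\tau$ it is $o(1)$. By (H1), and since $t_1+3s'\le3s$, the point $y$ is $s$-steerable with witness $y'$.

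The Jacobian of $\psi^{t_1}$ on $B'$ is constant up to a factor $1+O(\rho^c)$. The $e^{-s'}$-neighborhood of the boundary of $\psi^{t_1}B'$ pulls back into the $\rho^{1.04}$-neighborhood of $\partial B'$. Averaging over the balls of radius $e^{-s'}$ contained in $\psi^{t_1}B'$, we obtain for large $s$
\begin{equation}\label{e:rec}
\beta(s)\ge(1-Ce^{-cs})\,\beta(0.95s).
\end{equation}

\emph{Initial scales.} By (H3) and concatenation, every ball $B^u(\zeta,2\delta)$ contains a point $w$ whose forward orbit lies in $\Omega$, makes a visit, and converges to the orbit of $p$. For a large marked time $N$, let $D$ be the closure of $\psi^{-N}B^u(\psi^Nw,2\delta)$. Then $D\subset B^u(\zeta,3\delta)$. Since the orbit of $p$ lies in $S$, all points of $D$ stay in $\Omega$ and make a visit during $[0,N]$. These properties persist for nearby $\zeta$ and $w$, so by compactness $N$ can be taken bounded. By (H2), each point of $\psi^{-N}B^u(\psi^Nw,\delta)$ can be slid along $\hat W^{uu}$ to a point of $D$ whose orbit is in $S$ at all marked times after $N$.

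Apply this with $\zeta=\psi^{t_2}z'$ and $t_2=[1.1s]$. For large $s$ we have $\psi^{-t_2}B^u(\zeta,3\delta)\subset B'$ and $t_2+N<3s$. Thus $y$ is $s$-steerable whenever $\psi^{t_2+N}y_1\in B^u(\psi^Nw,\delta)$. It follows that $\beta$ has a positive lower bound on $[s_0,2s_0]$, for each large $s_0$. Iterating \eqref{e:rec} proves the lemma, since the errors are summable.
\end{proof}

\subsection{Transport of Lebesgue points}
In this subsection $u\in\cF$ is nonnegative. We first move a Lebesgue point to an orbit that avoids the hole.

\begin{lem}\label{l:start}
Suppose that $u$ vanishes on a set of positive measure. For every small $r$ there are $t$ and $x$ such that $u^t_r(x)=o(1)$, the forward orbit of $x$ lies in $\Omega$, and this orbit is in $S$ at all marked times after $0.3n$.
\end{lem}

\begin{proof}
For $0\le j\le10$ put $n_j=1.5^{j-10}n$, $r_j=e^{-n_j}$ and $t_j=[0.01n_j]$. To \emph{correct} a point $y$ at stage $j$, apply (H2) for $\varphi$ at time $[0.3n_j]$. This replaces $y$ by $h^u_ay$, with $|a|\le r_j^{0.59}$, whose orbit is in $S$ at all later marked times. By Lemma \ref{l:av}(2), averages at radius $r_j$ change by $o(1)$.

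Let $x_0$ be the correction of a fixed Lebesgue point at which $u=0$. Suppose that $v_{r_j}(x_j)=o(1)$, where $v=u^{t_0+\dots+t_{j-1}}$. Lemma \ref{l:av}(3) gives $y\in B(x_j,r_j)$ with $v^{t_j}_{r_{j+1}}(\varphi^{t_j}y)=o(1)$. Let $x_{j+1}$ be the correction of $\varphi^{t_j}y$ at stage $j+1$, and finally put $x=x_{10}$.

Along the orbit of $y$, the new correction is made at time $t_j+[0.3n_{j+1}]\le0.46n_j$. Until then the orbits of $y$ and $x_j$ are $o(1)$-close. Successive corrections are made at increasing times, with gaps tending to infinity. Hence the final orbit is within $\delta+o(1)$ of $S$ at every marked time after the first correction. Since $\sum_{j<10}t_j>n_0$, this covers the whole forward orbit of $x$.
\end{proof}

The next lemma inserts one visit, at the cost of a bounded factor in the average. Put $\e=10^{-4}$.

\begin{lem}\label{l:step}
Suppose that the forward orbit of $x$ lies within $o(1)$ of $\Omega$, and is in $S$ at all marked times $\ge(1-2\e)n$. Put $r'=r^{1+10\e}$ and $t=[10\e n/2.1]$. Then there is $y'\in B(x,r)$ such that:
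\begin{enumerate}
\item the orbits of $x$ and $y'$ are $o(1)$-close during $[-n/2.1,(1-2\e)n]$;
\item afterwards the orbit of $y'$ lies in $\Omega$, makes a visit before time $(1+3\e)n$, and is in $S$ at all marked times $\ge(1+3\e)n$;
\item $u^t_{r'}(\varphi^ty')\le Cu_r(x)+o(1)$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $t_0=[(1-\e)n]$ and $s=1.2\e n$. For $\kappa\in\{\frac14,\frac12\}$ let
\[
Q_\kappa=\{y\in B(x,\kappa r):\ d(\psi^\tau y,\psi^\tau x)\le\kappa r^{0.9\e}\text{ for }0\le\tau\le t_0\}.
\]
We first show that these sets are slabs of thickness about
\[
\sigma=r^{0.9\e}\big/\|D\psi^{t_0}|\hat E^{uu}(x)\|\le r^{1.9}.
\]
In normal coordinates at $x$, consider the lines parallel to $e=e^u(x)$. They are uniformly transverse to the hyperplane $E^{cs}(x)=\hat E^{cs}(x)$. As long as the orbit of $y$ stays within $O(r^{0.9\e})$ of that of $x$, and $\tau\le t_0$, the vector $D_y\psi^\tau e$ is uniformly transverse to $\hat E^{cs}$. By H\"older continuity its length is comparable to $\|D\psi^\tau|\hat E^{uu}(x)\|$. So each line meets $Q_{1/2}$ in a set of diameter at most $C\sigma$.

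On the other hand, each line through $B(x,cr)$ meets the center-stable plaque of $x$ for $\psi$ inside $B(x,r/8)$. By (F3), the intersection point stays within $Cr^{\e-2\eta}=o(r^{0.9\e})$ of the orbit of $x$ until time $t_0$. A segment of length $c\sigma$ about it therefore lies in $Q_{1/4}$. Thus
\[
m(Q_{1/4})\ge c\,(\sigma/r)\,m(B(x,r)).
\]

If $y\in Q_{1/4}$, then $\psi^{-t_0}B^u(\psi^{t_0}y,e^{-s})\subset Q_{1/2}$, because $e^{-s}=o(r^{0.9\e})$ and $e^{-s-(1-\eta)t_0}=o(r)$. Let $G$ be the set of $y\in Q_{1/2}$ such that $\psi^{t_0}y$ is $s$-steerable. Integrate Lemma \ref{l:steer} over the centers in $\psi^{t_0}Q_{1/4}$, on each unstable plaque. By (F2) and the invariance of $m$, this gives $m(G)\ge c\,m(Q_{1/4})$.

Now let $F(y)=u^t_{r'}(\varphi^ty)$. Inside $B(x,r)$ we have $h^u_by=y+be+O(r^{1+\theta})$, and $\varphi^t$ expands lengths by at most $r^{-9.6\e}$. By items (1) and (2) of Lemma \ref{l:av}, the function $F$ varies by $o(1)$ on the part of each line inside $B(x,r)$. With item (3) we get
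\[
\int_{Q_{1/2}}F\,dm\le C\frac\sigma r\int_{B(x,3r/4)}\bigl(F+o(1)\bigr)dm
\le C\,m(G)\bigl(u_r(x)+o(1)\bigr).
\]
So some $y\in G$ has $F(y)\le Cu_r(x)+o(1)$. Let $\psi^{t_0}y'$ be a witness for $\psi^{t_0}y$. Then $d(y,y')\le r^{1.9}$, which gives (3).

Until time $t_0+[0.3s]$ the orbit of $y$ is $o(1)$-close to that of $x$, because $r^{0.9\e}e^{0.3(2+\eta)s}=o(1)$. At marked times up to then, the orbit of $y'$ is within $2\delta$ of that of $y$, and it is $o(1)$-close to it during $[0,(1-2\e)n]$. Together with (H1), this proves (2), and (1) for positive times. In particular the two flows agree along the forward orbit of $y'$. For negative times, (1) follows from $re^{(2+\eta)n/2.1}=o(1)$.
\end{proof}

By concatenation, fix a periodic point $q$ whose orbit lies in $\Omega$, makes a visit, and is joined to the orbit of $p$ in both directions by orbits in $\Omega$. Condition (H3), concatenation and compactness give the following statement and its time reversal.
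\begin{itemize}
\item[(H3$'$)] Every ball $B^u(x,2\delta)$ contains a point whose forward orbit lies in $\Omega$ and enters the local stable manifold of the orbit of $q$ within a bounded time.
\end{itemize}

\begin{prop}\label{p:transport}
If $u\in\cF$ is nonnegative and vanishes on a set of positive measure, then there are times $t(r)$ such that $u^{t(r)}_r(q)\to0$ as $r\to0$.
\end{prop}

\begin{proof}
Fix $J$ with $(1+10\e)^J\ge100$, and put $n_j=(1+10\e)^{j-J}n$. Apply Lemma \ref{l:start} at radius $e^{-n_0}$. Then apply Lemma \ref{l:step} at the radii $e^{-n_j}$, $0\le j<J$, each time replacing $(u,x)$ by $(u^t,\varphi^ty')$. Its hypothesis is reproduced, since $(1+3\e)n_j\le(1-2\e)n_{j+1}$. As $J$ is fixed, we end with a point $x$ and a time translate $v$ of $u$ such that $v_r(x)=o(1)$.

The first $j$ steps advance time by $(n_j-n_0)/2.1+O(1)$. By item (1) of Lemma \ref{l:step}, each step therefore moves all earlier visits by only $o(1)$. So the orbit of $x$ lies within $o(1)$ of $\Omega$ during $[-0.47n,\infty)$, and makes $J$ visits up to errors $o(1)$. The first ends before time $-0.45n$. The last takes place during $[0.998n,(1-2\e)n]$. Any two consecutive ones fit in an interval of length $20\e n=0.002n$.

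Apply (H3$'$) at $\psi^{[n]}x$ and pull back. This gives $x'\in\hat W^u(x)$ with $d(x,x')\le r^{0.99}$. Its orbit keeps the previous visits up to $o(1)$, and makes visits with bounded gaps from time $n+O(1)$ on. Hence $\varphi^\tau x'$ is $r$-regular for every $\tau\ge0$. Proposition \ref{p:flat} gives $v_r(x')=o(1)$. Choose $\tau\in[3n,4n]$ with $d(\varphi^\tau x',q)=o(r)$. Corollary \ref{c:slide} and Lemma \ref{l:av}(1) give $v^\tau_r(q)=o(1)$.
\end{proof}

\subsection{Proof of the criterion}

\begin{proof}[Proof of Theorem \ref{B}]
Let $A$ be an invariant set with $0<m(A)<1$. By (F4), Proposition \ref{p:transport} applies to $1_A$ and to $1-1_A$. Both are invariant, so both have average $o(1)$ on $B(q,r)$, which is absurd. Thus the flow is ergodic.

For the Kolmogorov property, consider
\[
\Gamma=\Bigl\{b\in\R:\ \sup_{u\in\cF}|u^b_r(q)-u_r(q)|\to0\text{ as }r\to0\Bigr\}.
\]
This is a subgroup of $\R$. It is closed, because the functions in $\cF$ are $1$-Lipschitz along the flow. We claim that $\Gamma=\R$.

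Suppose that the orbit of $z$ lies in $\Omega^+$ and that $z\in\hat W^u(\psi^{b^-}q)\cap\hat W^s(\psi^{b^+}q)$. For small $r$, all points on the orbits of $z$ and $q$ are $r$-regular. Let $P=2n+O(1)$ be a multiple of the period of $q$. At times $-P-b^-$ and $P-b^+$ the orbit of $z$ is within $o(r)$ of $q$. Corollary \ref{c:slide}, applied to this segment and to the orbit of $q$ over time $2P$, shows that
\begin{equation}\label{e:phase}
b^--b^+\in\Gamma .
\end{equation}

Given small unstable discs $U_0,U_1$ and stable discs $V_0,V_1$ of $\psi$ centered very near $p$, let $t_{ij}$ be the small time for which $\psi^{t_{ij}}U_i$ meets $V_j$. Put $\Delta=t_{00}-t_{01}-t_{10}+t_{11}$. Suppose that the backward orbits of the $U_i$ and the forward orbits of the $V_j$ lie in $\Omega^+$ and converge to the orbit of $q$. The alternating sum of \eqref{e:phase} over the four corners then gives $\Delta\in\Gamma$.

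By (H2) at $\hat h^u_{2\delta}p$, there is a point $\hat h^u_ap\ne p$ whose orbit is within $3\delta$ of $S$ at all marked times. There is a similar point $\hat h^s_bp\neq p$. Passing to iterates, we can make $|a|$ and $|b|$ comparable and arbitrarily small. Center $U_0$ and $V_0$ at $p$, $V_1$ at $\hat h^u_ap$, and $U_1$ at $\hat h^s_bp$. Applying (H3$'$) and its reversal at distant marked times, we see that these four discs are limits of discs of the kind just considered. Hence $\Delta\in\Gamma$. The form $\alpha$ vanishes on stable and unstable leaves, so Stokes' theorem gives, as in \cite{KB},
\[
|\Delta|=|ab\,\omega_p(\hat e^u,\hat e^s)|+o(a^2+b^2).
\]
Thus $\Gamma$ has arbitrarily small nonzero elements, and the claim follows.

Let $u\in\cF$ and $b\in\R$, and put $w=(u^b-u)/2\in\cF$. By the claim, $w^t_r(q)=o(1)$ uniformly in $t$. Suppose that $w\ge\kappa>0$ on a set of positive measure. Proposition \ref{p:transport}, applied to $\frac12\max(\kappa-w,0)$, gives $w^{t(r)}_r(q)\ge\kappa-o(1)$, a contradiction. Since $w$ has mean zero, it vanishes. So every $u\in\cF$ is invariant, hence constant.

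Finally, let $A$ belong to the Pinsker algebra. By (F4), the function $\frac12\int_0^s1_A\circ\varphi^t\,dt$ lies in $\cF$ for $0<s\le1$, so it is constant. Dividing by $s$ and letting $s\to0$ shows that $A$ is trivial.
\end{proof}

\section{Proof of Theorem \ref{A}}\label{s:A}

\subsection{Construction of the metrics}
Let $(M,g_0,J)$ be a closed complex hyperbolic manifold of real dimension $d+2\ge4$, with curvature in $[-4,-1]$; see \cite{Go}. Let $\cM$ be the bundle of rays in $T^*M$, with the Sasaki metric of $g_0$. Each $C^3$ metric $g$ identifies $\cM$ with its unit tangent bundle, and its geodesic flow with the Reeb flow of a $C^3$ form $\alpha_g$. We have $\alpha_{e^{2\phi}g}=e^\phi\alpha_g$.

The Jacobi operator of $g_0$ in the direction $v$ is $-4$ on $\R Jv$ and $-1$ on $B_v=\{v,Jv\}^\perp$. So the geodesic flow $\varphi_0$ is pinched Anosov, with exact rates $e^{\pm t}$ and $e^{\pm2t}$. Its strong bundles are orthogonal to the flow. Each unstable leaf is a Heisenberg group, on which $E^{wu}$ is the standard contact structure.

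\begin{prop}\label{p:metrics}
There is a nonempty $C^2$-open set $\cU$ of $C^3$ metrics with conjugate points whose geodesic flows are pinched and have a small hole. Moreover, $f=\varphi^T$ has the following properties, and so does its analogue for the reversed flow.
\begin{enumerate}
\item Write $D_pf=L\oplus\lambda$ on $\hat E^{wu}(p)\oplus E^{uu}(p)$. There is $\eta'>0$ such that $\lambda<\mu^{2-5\eta'}$ for the modulus $\mu$ of every eigenvalue of $L$. If $d=2$, these eigenvalues are not real.
\item There is $y_*\in W^{uu}(p)$ such that $\|Df|E^{cs}\|\le e^{(1+\eta')T}$ and $\|Df|E^{uu}\|\ge e^{(2-\eta')T}$ at $f^ky_*$ for all $k\ge0$.
\item No relatively closed $C^1$ hypersurface of $B^u(p,\delta)$ through $p$ is everywhere tangent to $E^c$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{The two arcs.} Choose a prime closed geodesic $\gamma$ and a multiple $T_0\ge10$ of its length. If $d=2$, we require the holonomy of $B$ over time $T_0$ to be a rotation different from $\pm I$. This is possible for the following reason. A loxodromic element of $SU(2,1)$ has eigenvalues $e^{\pm l+i\beta},e^{-2i\beta}$ and rotates $B$ by $e^{-3i\beta}$. If this number is real, so is the cube of the trace. By Borel's density theorem that cannot happen on a whole lattice. Also, of two consecutive powers of a nonreal number, at least one is nonreal.

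Let $c_2$ be a short arc of $\gamma$ containing no self-intersection point of $\gamma$. Let $c_1$ be an embedded geodesic arc of length $5$, disjoint from $\gamma$, on a geodesic that is neither closed nor asymptotic to $\gamma$ at either end. Since $\dim M\ge3$, almost every initial vector gives such an arc. Let $Z_i\subset\cM$ be the set of directions tangent to $c_i$, with both orientations.

\emph{Keeping away.} Put $Z=\varphi_0^{[-2T_0,2T_0]}Z_1$ and $Z^*=Z\cup\{\pm\dot\gamma\}$. The set $Z^*$ is a finite disjoint union of compact arcs and circles tangent to the flow. Take $\delta$ small, and consider an arc of length $200\delta$ nearly tangent to a strong bundle of $\varphi_0$. It is nearly orthogonal to $Z^*$, so its points within $20\delta$ of $Z^*$ lie in a subarc of length $50\delta$. It thus contains a subarc of length $2\delta$ at distance at least $20\delta$ from $Z^*$. Nested arcs now give:
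\begin{itemize}
\item[($*$)] If a diffeomorphism expands by at least $100$ the leaves of an invariant foliation nearly tangent to a strong bundle of $\varphi_0$, then every leaf arc of length $2\delta$ contains a point all of whose positive iterates are at distance at least $20\delta$ from $Z^*$.
\end{itemize}
Let $S=\{x:d(x,Z)\ge20\delta\}$. For small $\delta$ it contains a neighborhood of $\dot\gamma$.

The weak stable manifold of $\dot\gamma$ is dense, so it meets every unstable ball of radius $\delta/2$. It is disjoint from $Z_1$. By transversality and compactness, the intersection points can be chosen to reach the local weak stable manifold in bounded time, with forward orbits uniformly far from $Z_1$. The same is true for the reversed flow. Choose an open set $\Omega$ containing the closure of these half-orbits and the compact set $\varphi_0^{[-2T_0,2T_0]}\{d(\cdot,S)\le10\delta\}$, with $\overline\Omega\cap Z_1=\emptyset$. Choose $\Omega^+\supset\overline\Omega$ and a smooth function $\zeta$ that vanishes on $\Omega^+$ and equals $1$ near $Z_1$.

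Let $\psi$ be any contact flow sufficiently $C^1$-close to $\varphi_0$ on $[-1,1]\times\cM$. It is pinched Anosov, and $\dot\gamma$ continues to the orbit of a point $p=\psi^Tp$ with $T$ close to $T_0$. All requirements on $\psi$ in (H1)--(H3) hold. Property (3) also holds, provided that $\psi$ is close enough to $\varphi_0$ and $E^c$ is close enough to the center bundle of $\varphi_0$. Otherwise the hypersurfaces would contain graphs over a disc of fixed size, and a limit of these would be an integral hypersurface of the Heisenberg contact structure.

\emph{The deformation.} Choose smooth functions $\kappa_i$ compactly supported in the interior of $c_i$. We take $0\le\kappa_1\le2$, with $\kappa_1=2$ on an interval of length $4$. We take $\kappa_2\le0$, not identically zero, with $\|\kappa_2\|_\infty<\eta$ small. Choose cutoffs $\chi_j:[0,\infty)\to[0,1]$, equal to $1$ near $0$ and supported in $[0,1/j]$, such that $|\rho\chi_j'(\rho)|+|\rho^2\chi_j''(\rho)|\le1/j$. Slowly varying functions of $\log\rho$ have this property. In Fermi coordinates $(t,y)$ along $c_i$, let $y_B$ be the component of $y$ in $B$, and put
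\begin{equation}\label{e:def}
\phi^i_j=-\tfrac12\kappa_i(t)\chi_j(|y|)\,|y_B|^2,\qquad g_j=e^{2\phi^1_j+2\phi^2_j}g_0 .
\end{equation}
In the rest of this proof $o(1)$ refers to $j\to\infty$. We have $\phi^i_j\to0$ in $C^1$ and
\[
\operatorname{Hess}\phi^i_j=-\kappa_i\chi_j|dy_B|^2+o(1).
\]
For orthonormal $v,w$, the sectional curvature of $e^{2\phi}g_0$ is
\[
e^{-2\phi}\bigl(K_{g_0}(v,w)-\operatorname{Hess}\phi(v,v)-\operatorname{Hess}\phi(w,w)+O(|d\phi|^2)\bigr).
\]

For large $j$, both $c_1$ and $\gamma$ remain geodesics, with the same parallel transport. Along $c_i$ the Jacobi equation is $Y''=4Y$ on $\R Jv$ and $Y''=(1-\kappa_i)Y$ on $B$. Since $4>\pi$, the index form of $c_1$ takes negative values, so all metrics $C^2$-close to $g_j$ have conjugate points. Along $\gamma$ we have $\lambda=e^{2T_0}$, while $L$ is the holonomy multiplied by a number $\mu$ independent of $j$. Comparison of Riccati equations gives $\mu>e^{T_0}$. This proves (1), with $\eta'$ independent of $j$.

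\emph{Transverse passages are short.} Fix a neighborhood $U$ of $Z_i$ and flows converging to $\varphi_0$ in $C^0$. The time that a unit orbit segment spends over $\operatorname{supp}\phi^i_j$ and outside $U$ is then $o(1)$, uniformly. Indeed, a limit segment is a $g_0$-geodesic, and it meets $c_i$ with direction outside $U$ at only finitely many times.

\emph{Pinching.} The structure $J$ is orthogonal for $g_j$, and its covariant derivative is $o(1)$. Split the perpendicular Jacobi fields along a $g_j$-geodesic, and their derivatives, according to $\R Jv\oplus B_v$. By the curvature formula and the previous paragraph, the Jacobi system differs from a system
\[
Y_A''=4Y_A,\qquad Y_B''=k(t)Y_B,\qquad -1\le k\le1+\eta,
\]
by a bounded term whose norm has integral $o(1)$ on each unit interval. In the second block, $(|Y_B|^2+|Y_B'|^2)^{1/2}$ changes at exponential rate at most $|1+k|/2\le1+\eta/2$. By Gronwall's inequality and the cone criterion, the flow of $g_j$ is pinched for large $j$. Its three bundles, and its rates on the strong bundles, converge uniformly to those of $\varphi_0$.

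So ($*$) applies to $f$ and to $f^{-1}$. It gives (H2) for $\varphi$, and also a point $y_*\in W^{uu}(p)$ whose forward orbit avoids a fixed neighborhood of $Z_1\cup Z_2$. Along that orbit all passages are transverse, so we may take $k=1$ above. This proves (2) for large $j$.

\emph{The Anosov flow.} For $g$ near $g_j$, let $\psi$ be the Reeb flow of $e^{-\zeta\phi^1_j}\alpha_g$. This form equals $\alpha_g$ on $\Omega^+$. For $g=g_j$ it is $e^{(1-\zeta)\phi^1_j+\phi^2_j}\alpha_{g_0}$, so its Reeb field converges in $C^0$ to that of $\varphi_0$. The derivatives of the two fields differ by $O(\|\kappa_2\|_\infty)+o(1)$ outside the support of $(1-\zeta)\phi^1_j$. On that support they are bounded, and a unit orbit segment spends time $o(1)$ there. By Gronwall's inequality, $\psi$ is as $C^1$-close to $\varphi_0$ as required, if we first take $\kappa_2$ small and then $j$ large.

Fix such a $j$. All the conditions we have used persist for $g$ in a small $C^2$-neighborhood $\cU$ of $g_j$, and all the arguments apply equally to the reversed flows.
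\end{proof}

\subsection{Verification of the roughness property}\label{ss:rough}
Fix $g\in\cU$, and let $W=\bigcup_{k\ge0}f^kB^u(p,\delta)$ be the unstable manifold of $p$ for $f$. Sternberg's theorem \cite{St} says that a $C^2$ contraction is locally $C^2$-conjugate to its linear part if every product of two eigenvalues is smaller in modulus than every eigenvalue. By Proposition \ref{p:metrics}(1), it applies to $f^{-1}|W$. We obtain global $C^2$ coordinates on $W$ in which
\[
f(\mathbf x,z)=(L\mathbf x,\lambda z),\qquad(\mathbf x,z)\in\R^d\times\R .
\]
Two points of a strong unstable leaf approach each other under $f^{-j}$ faster than $L^{-j}$ contracts any vector. So the strong unstable leaves in $W$ are the vertical lines.

The forms $\alpha$ and $\omega$ vanish on $TW$, and $E^{uu}\subset TW$. Hence $H=TW\cap E^c$ is the kernel of $\omega(\cdot,e^s)$ on $TW$, and it is transverse to the vertical. Write $H_y=\{(\xi,\ell_y\xi):\xi\in\R^d\}$, where $\ell_y$ is a linear form. Then $\ell_p=0$, and invariance of $H$ gives
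\begin{equation}\label{e:scale}
\ell_{f^{-j}y}=\lambda^{-j}\,\ell_y\circ L^j .
\end{equation}
On $TW$ the form $\omega(\cdot,e^s)$ is a nonvanishing multiple of $dz-\ell$, and the coordinates are $C^2$. So, for $y$ and $y'=h^u_ay$ in a fixed compact part of $W$ and a unit vector $v=(\xi,\ell_y\xi)$,
\begin{equation}\label{e:compare}
c|(\ell_y-\ell_{y'})\xi|-C|a|\le R^u(v,a)\le C|(\ell_y-\ell_{y'})\xi|+C|a| .
\end{equation}
Define
\[
N_y=\{\xi\in\R^d:\ \ell_{y'}\xi=\ell_y\xi\text{ for all }y'\in W^{uu}(y)\}.
\]
We have $N_{fy}=LN_y$. For each $k$, the set $\{y:\dim N_y\le k\}$ is open, $f$-invariant, and a union of vertical lines.

\begin{lem}\label{l:N}
If the set $\{y:\dim N_y\le k\}$ is nonempty, it meets $\cH$. If $N_y=0$ for some $y\in W$, the point $y^u$ of Definition \ref{d:rough} exists for every $K$.
\end{lem}

\begin{proof}
By invariance the set meets $B^u(p,\delta)$. Sliding vertically by (H2), we find a point of the set whose orbit is within $2\delta$ of $S$ at all marked times. Applying (H3) at a late marked time gives points of $\cH\cap W$ arbitrarily close to it.

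Now let $y\in\cH\cap W$ have $N_y=0$. There are finitely many $y_i\in W^{uu}(y)$ such that $\max_i|(\ell_y-\ell_{y_i})\xi|\ge c|\xi|$ for all $\xi$. By \eqref{e:scale} and \eqref{e:compare}, every unit vector $v\in H_{f^{-j}y}$, with first component $\xi$, satisfies $R^u(v,a)\ge\lambda^{-j}(c|L^j\xi|-C)$ for some $|a|\le C\lambda^{-j}$. Since $L$ is expanding, we can take $y^u=f^{-j}y$ with $j$ large.
\end{proof}

In the next two lemmas $d=2$. We choose the coordinates so that $L$ is $\mu$ times a rotation different from $\pm I$.

\begin{lem}\label{l:one}
There is $y\in W$ with $N_y\ne\R^2$.
\end{lem}

\begin{proof}
Otherwise $\ell_y=\ell(\mathbf x)$ does not depend on $z$. We can then measure its regularity at $\mathbf x=0$ using the point $y_*$ instead of $p$.

The center-stable plaque of $y_*$ meets $W$ in a $C^1$ graph over a neighborhood of $0\in\R^2$. Let $y$ be the point of this graph over $\mathbf x$. By Proposition \ref{p:metrics}(2),
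\[
d_k:=d(f^ky,f^ky_*)\le C|\mathbf x|e^{(1+2\eta')kT}\qquad(0\le k\le k_*),
\]
where $k_*$ is the last index for which the right side is below a small fixed constant. In a chart, write $E^{cs}(f^ky)$ as the graph of a linear map from $E^{cs}(f^ky_*)$ to $E^{uu}(f^ky_*)$, and let $\Delta_k$ be its norm. Since $f$ is $C^2$, the same item gives
\[
\Delta_k\le e^{-(1-3\eta')T}\Delta_{k+1}+Cd_k .
\]
As $\Delta_{k_*}\le1$, summation yields $\Delta_0\le C|\mathbf x|e^{5\eta'k_*T}\le C|\mathbf x|^{1-5\eta'}$.

We have $H=TW\cap E^{cs}$ and $\ell(0)=0$, so $|\ell(\mathbf x)|\le C|\mathbf x|^{1-5\eta'}$ near $0$. For any fixed $\mathbf x$, equation \eqref{e:scale} now gives
\[
|\ell(\mathbf x)|=(\lambda/\mu)^j|\ell(L^{-j}\mathbf x)|\le C\bigl(\lambda\mu^{-(2-5\eta')}\bigr)^j\longrightarrow0 .
\]
Thus the plane $z=0$ is tangent to $E^c$, contrary to Proposition \ref{p:metrics}(3).
\end{proof}

\begin{lem}\label{l:two}
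There is $y\in W$ with $N_y=0$.
\end{lem}

\begin{proof}
Suppose not. By Lemmas \ref{l:N} and \ref{l:one}, there is $y\in\cH\cap W$ near which $N$ is a line field. It is continuous there, being the kernel of a continuous nonzero linear form. We regard its lines as lying in $H$, and transport them by the flow.

Choose $t_i\to\infty$ with $\varphi^{t_i}y\to p$. Let $D_i=B^u(\varphi^{t_i}y,\delta_1)$, where $\delta_1$ is so small that the backward orbits of these discs lie in $\Omega$. The discs converge to $B^u(p,\delta_1)$. Every unit vector $w$ of the transported line field on $D_i$ satisfies
\begin{equation}\label{e:lip}
R^u(w,b)\le K_0|b|\qquad(|b|\le1).
\end{equation}
To see this, pull $w$ back by a large time $t$ to a vector in $N$ based near $p$ in $W$, and let $v$ be its normalization. By \eqref{e:compare}, $R^u(v,a)\le C|a|\le Ce^{-(2-\eta)t}$ for the corresponding $a$. Lemma \ref{l:prop} gives \eqref{e:lip} as $t\to\infty$.

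Next we show that these line fields have a continuous limit. Identify $H$ with $\hat E^{wu}$ by projecting along $E^{uu}$. Because $L$ has nonreal eigenvalues, there is a H\"older inner product on $\hat E^{wu}$ for which $D\psi^t$ is conformal along the orbit of $p$. Backward orbits from $D_i$ approach the orbit of $y$ exponentially, and the latter approaches the orbit of $p$ exponentially at both ends. The deviations from conformality along them are therefore summable. So the induced maps on lines are uniformly Lipschitz, over all segments of these backward orbits. Comparing the orbits of $z,z'\in D_i$ one unit of time at a time, we get
\[
\angle(N_z,N_{z'})\le C\angle\bigl(N_{\varphi^{-t_i}z},N_{\varphi^{-t_i}z'}\bigr)+Cd(z,z')^c .
\]
The first term on the right tends to zero uniformly, by continuity of $N$ at $y$. A subsequence therefore converges to a continuous line field $N^\infty\subset H$ on $B^u(p,\delta_1)$, which also satisfies \eqref{e:lip}.

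Choose $y'\in W^{uu}(y)$ with $\ker(\ell_y-\ell_{y'})=N_y$. Let $\xi_j$ be the first component of a unit vector in $N^\infty$ at $f^{-j}y$. By \eqref{e:scale}, \eqref{e:compare} and \eqref{e:lip}, the numbers $(\ell_y-\ell_{y'})L^j\xi_j$ are bounded. So $\xi_j$ makes angle $O(\mu^{-j})$ with $L^{-j}N_y$. Since $N^\infty$ is continuous at $p$, the lines $L^{-j}N_y$ converge. This is impossible, because $L$ rotates lines by a fixed nonzero angle.
\end{proof}

\subsection{End of the proof}
Let $d=2$, and let $\cU$ be given by Proposition \ref{p:metrics}. Every $g\in\cU$ has conjugate points, and its geodesic flow is pinched with a small hole. By Lemmas \ref{l:N} and \ref{l:two}, applied to the flow and to its reversal, it is rough. The contact volume is the Liouville measure, so Theorem \ref{B} gives Theorem \ref{A}. \qed

\section{Further comments and results}\label{s:more}

In the proof of Theorem \ref{A}, the assumption $d=2$ served only for Lemmas \ref{l:one} and \ref{l:two}. In higher dimensions we replace them by a perturbation.

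\begin{proof}[Proof of Theorem \ref{C}]
Take $\cU$ from Proposition \ref{p:metrics}. By Lemma \ref{l:N} and Theorem \ref{B}, it suffices to show that the metrics with $N_p=0$, for the flow and for its reversal, form a $C^3$-open and $C^2$-dense subset of $\cU$.

In a local chart at $p$, the linearizing coordinates are the limit of $(L\oplus\lambda)^j\circ f^{-j}$. By Proposition \ref{p:metrics}(1), the convergence is exponential in $C^1$, locally uniformly for $f$ in the $C^2$ topology. Since $e^s$ also varies continuously, $\ell$ depends continuously on $g\in C^3$. The condition $N_p=0$ says that finitely many forms $\ell_{y_i}$, with $y_i\in W^{uu}(p)$, have trivial common kernel. It is therefore open.

For density, let $g\in\cU$ be smooth, and suppose that $0\ne\xi\in N_p=\bigcap_{i\le k}\ker\ell_{y_i}$. Let $\gamma$ now denote the closed $g$-geodesic of $p$. Choose $y\in W^{uu}(p)\setminus\{p\}$ whose unoriented geodesic differs from those of the $y_i$. This geodesic is not closed. The backward rays of $y$ and of the $y_i$ accumulate only on $\gamma$. So the forward ray of $y$ contains a short embedded arc $c$ disjoint from these backward rays and from $\gamma$.

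Deform $g$ near $c$ as in \eqref{e:def}, with a bump function $\kappa$ and with $|y_B|^2$ replaced by a small quadratic form $Q$ on the normal space. This perturbation is $C^2$-small, uniformly for large $j$. It does not change $W$ or its coordinates near $y$ and the $y_i$. Along $c$ it adds $\kappa Q$ to the Jacobi operator, and the effect of transverse passages over any bounded time tends to zero as $j\to\infty$. By the cone criterion, $e^s$ is determined to any given accuracy by a bounded piece of the forward orbit. So the vectors $e^s(y_i)$ converge to their old values, and $e^s(y)$ converges to the strong stable vector of the modified Jacobi equation.

Let $Y$ and $Y_s$ be the original Jacobi fields of the vectors $(\xi,0)$ and $e^s$ at $y$. In the limit, $\omega((\xi,0),e^s(y))$ is a nonzero multiple of
\[
\int_c\kappa\,Q(Y,Y_s)\,dt+O(\|Q\|^2).
\]
Both fields have isolated zeros, so this is nonzero for suitable $\kappa$ and arbitrarily small $Q$. For large $j$, the new form $\ell_y$ is then independent of a basis chosen among the $\ell_{y_i}$, and $\dim N_p$ drops. After finitely many steps, $N_p=0$. We then treat the reversed flow in the same way. Choosing each new arc on a new geodesic, and disjoint from all the rays already used, preserves the earlier conclusions.
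\end{proof}

We do not know whether every metric in $\cU$ is ergodic when $d>2$. Our argument does not exclude a proper nonzero subspace contained in all the $N_y$. We have not treated the quaternionic examples of \cite{CP,JPR2}, whose strong bundles have dimension three, and the construction says nothing about odd dimensions. It also remains open whether the flows in Theorem \ref{A} are Bernoulli, since the proof gives no information on their center Lyapunov exponents.

\end{document}
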